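\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}

\title[Ancient solutions and needle crystals]
{Classification of global solutions\\ to the parabolic obstacle problem\\ and uniqueness of needle crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
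We show that every nonnegative ancient solution of $\Delta w-\partial_tw=\chi_{\{w>0\}}$ in $\R^n$ is convex in space-time, and that it grows either at most quadratically or at least exponentially. In the first case, which includes all blow-up limits, we prove that the solution is stationary or belongs to an explicit family, with coincidence sets $\{t\geq q(x)\}$ for convex polynomials $q$ of degree at most two. This is the parabolic counterpart of the Eberle--Figalli--Weiss classification.

The proof combines a convexity estimate, derived from the Appell transformation, with a removable singularity theorem at infinity modeled on work of Gama, Mart\'in and M\o ller on translating solitons.

As an application, the paraboloids of Ivantsov and Horvay--Cahn, together with their degenerate forms, are the only traveling waves of the supercooled Stefan problem whose interface is an entire graph. This holds in every dimension, with no symmetry or asymptotic assumption.
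\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The shape of a free boundary near its singular points is governed by the solutions defined on all of space. Rescaling about a fixed point produces only homogeneous solutions, but when the center is allowed to move, non-homogeneous ones appear, and these are much harder to identify. For the classical obstacle problem they were recently classified by Eberle, Figalli and Weiss \cite{EFW}. We study the same question for the parabolic obstacle problem
\begin{equation}\label{POP}
\Delta w-\partial_tw=\chi_{\{w>0\}},\qquad w\geq0 .
\end{equation}
An \emph{ancient solution} is a continuous function on $\R^n\times(-\infty,T)$, where $n\geq1$ and $T\leq+\infty$, which satisfies \eqref{POP} in the sense of distributions. Equation \eqref{POP} is the time-integrated form of the one-phase Stefan problem: the coincidence set $K:=\{w=0\}$ is the ice, and $\partial_tw$ is the temperature of the water. We call $w$ \emph{melting} if it is nondecreasing in $t$. The opposite case, $\partial_tw\leq0$, describes the freezing of a supercooled liquid.

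In this paper, we classify the ancient solutions of subexponential growth. They include the global solutions in the usual sense, namely those with $w\leq C(1+|x|^2+|t|)$. Given a convex polynomial $q$ on $\R^n$ of degree at most two, set
\[
q_\sigma(x):=\min_{y\in\R^n}\Big\{q(y)+\frac{|x-y|^2}{4\sigma}\Big\},\qquad
m_q(\sigma):=\frac{e^{-\sigma}}{\sqrt{\det(I+2\sigma D^2q)}},
\]
and
\begin{equation}\label{model}
w_q(x,t):=\int_0^\infty\big(q_\sigma(x)-t\big)_+\,m_q(\sigma)\,d\sigma .
\end{equation}
This function solves \eqref{POP} on $\R^{n+1}$, with coincidence set $\{t\geq q(x)\}$. Formula \eqref{model} collects the classical explicit solutions of the theory of solidification: growing ellipsoids, translating paraboloids, cylinders over these, planar fronts, and $(c-t)_+$. Our main theorem says that there are no others.

\begin{thmA}[Classification of global solutions]
For an ancient solution $w$, the following are equivalent:
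\begin{itemize}
\item[(1)] $\partial_tw\leq0$.
\item[(2)] For some $t_0<T$,
\[
\liminf_{r\to\infty}\frac1r\log\Big(1+\max_{|x|\leq r}w(x,t_0)\Big)=0 .
\]
\item[(3)] Either $w$ is independent of $t$, or $w=w_q$ for a unique convex polynomial $q$ of degree at most two.
\end{itemize}
\end{thmA}

The time-independent alternative is the subject of \cite{EFW}: if such a solution is not identically zero and its coincidence set has interior points, then that set is a half-space, an ellipsoid, a paraboloid, or a cylinder over an ellipsoid or a paraboloid. Our proofs do not use this result, but together with it Theorem A gives a complete list.

Theorem A rests on two results which require no growth condition at all. The first also requires no sign condition on the temperature.

\begin{thmB}[Space-time convexity]
Every ancient solution is a convex function of $(x,t)$.
\end{thmB}

For the second, let $G_\sigma(x)=(4\pi\sigma)^{-n/2}e^{-|x|^2/4\sigma}$, and define the heat potential of the coincidence set by
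\begin{equation}\label{potential}
N(x,t):=\int_0^\infty\!\!\int_{\R^n}G_\sigma(y)\,\chi_K(x-y,t-\sigma)\,dy\,d\sigma .
\end{equation}
Let $\mathscr H$ be the set of smooth convex functions $h$ on $\R^n\times(-\infty,T)$ such that $\Delta h-\partial_th=1$ and $\partial_th<0$ somewhere.

\begin{thmC}[Removable singularities at $\infty$]
Let $w$ be an ancient solution which is not melting. Then there are $C,\kappa>0$ and an affine function $\ell$ with
\[
0\leq N(x,t)\leq Ce^{\kappa(t-\ell(x))},
\]
and $h:=w-N$ belongs to $\mathscr H$. The map $w\mapsto h$ is a bijection from the non-melting ancient solutions onto $\mathscr H$.
\end{thmC}

The set $\mathscr H$ is described explicitly in Proposition \ref{prop:LK}. It is infinite-dimensional, and it shows that the growth condition in Theorem A is sharp. The only ancient solutions that these theorems and \cite{EFW} do not parametrize are the melting ones of exponential growth, for which we prove convexity but no classification.

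\subsection{Proof ideas}
The strategy comes from the work of Gama, Mart\'in and M\o ller \cite{GMM} on translating solitons of the mean curvature flow. They study equations whose linear part is the drift Laplacian $L=\Delta+\partial_n$ by reading the drift direction as time, and they find that the two ends of the drift axis behave differently. On a wedge pointing in the direction of motion, bounded solutions converge exponentially fast, as is shown with barriers made of sums of exponentials. In the opposite direction no local argument can give a limit. There the behavior is inherited from the wedge, through the potential theory of $L$ and a Phragm\'en--Lindel\"of principle (see \cite[Sections 3--5]{GMM}).

A traveling wave of \eqref{POP} solves $Lw=\chi_{\{w>0\}}$, with the same operator $L$, and \eqref{potential} is then the Yukawa-type potential for $L$ used in \cite{GMM}. Their principle suggests that one should not analyze the tail of the crystal at all. It should be enough to identify the solution on a wedge ahead of the tip, where the free boundary is absent and its influence is exponentially small. We carry this out for general ancient solutions, with a backward cone in space-time in place of the wedge.

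The main difficulty is to show that a cone free of ice exists. In \cite{GMM} the wedges come from the geometry of the surfaces. Here a blow-down argument only keeps the ice out of regions $|x|\leq A\sqrt{|t|}$, which does not make the integral \eqref{potential} converge. Theorem B removes this difficulty, because it confines $K$ to a half-space of space-time. To prove it, we compare $w$ with the average of two of its Appell transforms, based at a remote time $-s$. These transforms act as multiplications at time $-s$, and they become opposite translations at time $0$ as $s\to\infty$.

\subsection{Applications}
A \emph{needle crystal} is a solid $\{x_n\leq\zeta(x')\}$ which advances with velocity $\ee_n$ into a supercooled liquid. In the absence of surface tension, the undercooling $u$ (minus the temperature) satisfies
\begin{equation}\label{needle}
\begin{cases}
\Delta u+\partial_nu=0,\quad u\geq0 & \text{in }\Omega:=\{x_n>\zeta(x')\},\\
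u=0,\quad \partial_\nu u=\nu\cdot\ee_n & \text{on }\partial\Omega,
\end{cases}
\end{equation}
where $\nu$ is the upward unit normal. Ivantsov \cite{Iv} found in 1947 that paraboloids of revolution solve this problem, and Horvay and Cahn \cite{HC} extended this to elliptic paraboloids. We prove the converse.

\begin{thmD}[Uniqueness of needle crystals]
Let $n\geq2$, let $\zeta\in C^1(\R^{n-1})$, and let $u\in C^2(\Omega)\cap C^1(\overline\Omega)$ solve \eqref{needle}. Then $\zeta$ is a concave polynomial of degree at most two, and $u=-\partial_tw_q(\cdot,0)$ for $q(x)=x_n-\zeta(x')$. In particular $u$ is bounded, and Ivantsov's relation holds:
\[
\sup_\Omega u=\int_0^\infty\frac{e^{-\sigma}\,d\sigma}{\sqrt{\det(I-2\sigma D^2\zeta)}}\leq1 .
\]
\end{thmD}

Likewise, bounded crystals which grow self-similarly are ellipsoids (Corollary \ref{cor:selfsim}). Our last application describes an arbitrary local solution at all small scales.

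\begin{thmE}[Local models]
For all $n$, $M$ and $\eps>0$ there is $r_0>0$ with the following property. Suppose that $0\leq w\leq M$ solves \eqref{POP} in $B_1\times(-1,1)$, and $w(0,0)=0$. Then for each $r\in(0,r_0]$ there is a function $W$, which is either a stationary solution on $\R^n$ or one of the $w_q$, such that
\[
\big|r^{-2}w(rx,r^2t)-W(x,t)\big|\leq\eps\qquad\text{for }|x|+|t|\leq1/\eps .
\]
\end{thmE}

\subsection{Overview of global solutions and needle crystals}
In the stationary case, the fact that bounded coincidence sets are ellipsoids goes back to Dive \cite{Dive} for $n=3$, and was proved in all dimensions by DiBenedetto--Friedman \cite{DF} and Friedman--Sakai \cite{FS}. Sakai \cite{Sakai} classified all solutions in the plane. The unbounded case was settled by Eberle, Shahgholian and Weiss \cite{ESW} for $n\geq6$ and by Eberle, Figalli and Weiss \cite{EFW} in general. From this literature we borrow the device of writing a solution as a polynomial plus a potential, and matching the polynomial with that of an explicit solution.

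The regularity theory for \eqref{POP} with $\partial_tw\geq0$ was founded by Caffarelli \cite{Caf}; see \cite{FRS} for the fine structure of the singular set. The work closest to ours is that of Caffarelli, Petrosyan and Shahgholian \cite{CPS}, who dropped the sign condition on $\partial_tw$. They determined the homogeneous ancient solutions, and showed that nonnegative global solutions of quadratic growth are convex in $x$ and nonincreasing in $t$. For $n=1$, Blanchet, Dolbeault and Monneau \cite{BDM} classified the homogeneous solutions defined for all times. To our knowledge, the shape of the non-homogeneous, time-dependent global solutions has remained undetermined. Theorem A determines it, and Theorem B extends the convexity statement of \cite{CPS} to space-time and to arbitrary growth.

The solutions $w_q$ themselves are not new. Besides the paraboloids of \cite{Iv,HC}, they include the spheres of Frank \cite{Frank} and the ellipsoids of Ham \cite{Ham}; see also Howison \cite{How}. The paraboloids are the starting point of the theory of dendritic growth \cite{Langer}, and non-axisymmetric corrections to them have been studied by perturbation expansions \cite{BB93,MCS}. Theorem D shows that no such correction, other than one leading to another quadric, extends to an exact solution of \eqref{needle}. We know of no earlier proof of this. Crystals which leave behind channels of liquid, such as the double fingers of \cite{BB95}, are not entire graphs and are outside the scope of Theorem D.

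\subsection{Outline of the paper}
Section \ref{sec:prelim} collects the facts about the heat equation that we use. In Section \ref{sec:apriori} we prove Theorem B and the gap between quadratic and exponential growth. Section \ref{sec:removable} contains the proof of Theorem C. In Section \ref{sec:examples} we compute the asymptotics of the solutions $w_q$, and give counterexamples to rigidity under exponential growth. These results are combined in Section \ref{sec:unique} to prove Theorem A. Theorems D and E are proved in Sections \ref{sec:needle} and \ref{sec:local}.

\section{Setup and preliminaries}\label{sec:prelim}

Since we assume nothing about growth, we must first justify the use of the heat kernel. We do so after fixing notation.

\subsection{Standard facts}
We write $H:=\Delta-\partial_t$, $P_\sigma f:=G_\sigma*f$ and $w(t):=w(\cdot,t)$. After a translation in time we assume $T>0$. A continuous function $z$ is \emph{subcaloric} if $Hz\geq0$ in the sense of distributions. We use the following classical facts.

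\begin{itemize}
\item[(F1)] Local bounds for $z$ and $Hz$ give local bounds for $D_x^2z$ and $\partial_tz$ in $L^p$, for every $p<\infty$. Hence a locally bounded sequence of solutions of \eqref{POP} subconverges locally uniformly. The limit is again a solution, because $Hw=0$ almost everywhere on $\{w=0\}$.

\item[(F2)] (Kato's inequality.) If $Hz\in L^\infty_{\rm loc}$, then $H(z_+)\geq\chi_{\{z>0\}}Hz$. Consequently, if $w$ solves \eqref{POP}, and $v\geq0$ satisfies $Hv\in L^\infty_{\rm loc}$ and $Hv\leq1$, then $(w-v)_+$ is subcaloric. This applies when $v$ is a solution or an average of two solutions.

\item[(F3)] If $z\geq0$ is subcaloric, then $z(x,t)$ is at most $C(n)$ times the mean of $z$ over $B_\rho(x)\times(t-\rho^2,t)$.

\item[(F4)] Let $z,g\geq0$ be $O(e^{C|x|^2})$ on $\R^n\times[t_0,t_1]$, with $z$ continuous and $Hz\geq-g$. Then
\[
z(t_1)\leq P_{t_1-t_0}z(t_0)+\int_{t_0}^{t_1}P_{t_1-t}\,g(t)\,dt,
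\]
with equality if $Hz=-g$. On short time intervals this is the maximum principle in Tychonoff's class, and the general case follows by iteration and Tonelli's theorem.
\end{itemize}

\subsection{Representation formula and blow-downs}
For $r>0$ we set $w^r(x,t):=r^{-2}w(rx,r^2t)$, which again solves \eqref{POP}.

\begin{lem}\label{lem:rep}
An ancient solution is $O(e^{C|x|^2})$ on each compact time interval, and
\begin{equation}\label{duhamel}
w(t)=P_sw(t-s)-s+\int_0^sP_\sigma\chi_K(t-\sigma)\,d\sigma\qquad(t<T,\ s>0).
\end{equation}
Moreover, the family $\{w^r\}_{r\geq1}$ is locally bounded in $\{t<0\}$.
\end{lem}

\begin{proof}
Fix $t_0<T$. For $t\geq t_0$, the function $z=w+t-t_0$ is nonnegative and $Hz=-\chi_K\leq0$. Comparing it with Dirichlet heat flows on larger and larger balls gives
\begin{equation}\label{moment}
\int G_{t-t_0}(y)\,w(y,t_0)\,dy\leq w(0,t)+t-t_0\qquad(t_0<t<T).
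\end{equation}
Fix $t$, and let $t_0$ range over a compact subinterval of $(-\infty,t)$. Then \eqref{moment} gives $\int_{B_1(x)}w(t_0)\leq Ce^{C|x|^2}$. As $w$ is subcaloric, (F3) gives the pointwise bound, and (F4) applied to $z$ gives \eqref{duhamel}.

Finally, \eqref{moment} with $t=0$ rescales to $\int G_s(y)w^r(y,-s)\,dy\leq w(0,0)+s$ for $r\geq1$. Another application of (F3) proves the last claim.
\end{proof}

By (F1), some sequence $w^{r_j}$ with $r_j\to\infty$ converges locally uniformly in $\{t<0\}$ to a function $w^\infty\geq0$. We call $w^\infty$ a \emph{blow-down} of $w$.

\begin{lem}\label{lem:sup}
Let $\phi\geq0$ be bounded and subcaloric on $\R^n\times(-\infty,t_1)$, with supremum $M$. Then $\phi(rx,r^2t)\to M$ in $L^1_{\rm loc}(\{t<0\})$ as $r\to\infty$.
\end{lem}

\begin{proof}
By (F4), $\phi(x,t)\leq\int G_{t+s}(x-y)\phi(y,-s)\,dy$ for large $s$. For fixed $(x,t)$ we have $\|G_{t+s}(x-\cdot)-G_s\|_{L^1}\to0$ as $s\to\infty$. Taking the supremum over $(x,t)$, we find that
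\[
\int G_s(y)\big(M-\phi(y,-s)\big)\,dy\longrightarrow0 .
\]
The integrand is nonnegative, so the claim follows on substituting $s=r^2|t|$ and $y=rx$.
\end{proof}

\section{A priori convexity and growth estimates}\label{sec:apriori}

Throughout this section $w$ is an arbitrary ancient solution. We first bound its second differences from below by a universal constant, and then improve the constant to zero. For $X=(x,t)$ and $V=(e,\lambda)\in\R^n\times\R$, we write
\[
S_Vw(X):=w(X+V)+w(X-V)-2w(X),\qquad t<T-|\lambda| .
\]

\subsection{Semiconvexity via the Appell transformation}
The next estimate plays the role that Hamilton's matrix Harnack inequality \cite{Hamilton} plays for the heat equation.

\begin{lem}\label{lem:semi}
We have $S_Vw\geq-\frac12|e|^2$. Equivalently, $w+\frac14|x|^2$ is convex in $(x,t)$.
\end{lem}

\begin{proof}
By translation it suffices to consider $X=(0,0)$ and $|\lambda|<T$.

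\smallskip\noindent\emph{Step 1. The transformation.}
For $a\in\R^n$ and $b\in\R$ set
\[
J:=1-b\sigma,\qquad
\Gamma(x,\sigma):=J^{-n/2}\exp\Big(\frac{\frac b4|x|^2+a\cdot x+|a|^2\sigma}{J}\Big).
\]
Where $J>0$, the function $\Gamma$ solves the heat equation in $(x,\sigma)$. The functions $Y:=(x+2a\sigma)/J$ and $\sigma/J$ satisfy $\partial_\sigma Y=2J^{-1}\nabla\log\Gamma$ and $\partial_\sigma(\sigma/J)=J^{-2}$. The chain rule therefore gives, for any $s$,
\begin{equation}\label{appell}
(\Delta-\partial_\sigma)\Big[\Gamma\,w\Big(Y,\frac\sigma J-s\Big)\Big]
=J^{-2}\,\Gamma\,(Hw)\Big(Y,\frac\sigma J-s\Big)\leq J^{-2}\Gamma .
\end{equation}
Let $s$ be large, put $\sigma=t+s\in[0,s]$, and choose
\[
a=\pm\frac e{2s},\qquad b=\pm\frac\lambda{s^2}.
\]
Denote by $w^\pm(x,t)\geq0$ the function in square brackets in \eqref{appell}, and by $f^\pm$ the corresponding $J^{-2}\Gamma$. The time argument $\sigma/J-s$ increases from $-s$ to $\pm\lambda/(1\mp\lambda/s)$, so $w^\pm$ is defined on $\R^n\times[-s,0]$ for large $s$. At $(x,t)=(0,0)$, the function $w$ is evaluated at $\pm V/(1\mp\lambda/s)$, and $\Gamma\to1$. Hence
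\begin{equation}\label{endpoints}
w^\pm(0,0)\longrightarrow w(\pm V)\qquad\text{as }s\to\infty .
\end{equation}

\smallskip\noindent\emph{Step 2. Comparison.}
At $t=-s$ the two factors $\Gamma$ are reciprocal, and both multiply $w(x,-s)$. So $w^++w^-\geq2w$ there. The function $z:=(2w-w^+-w^-)_+$ thus vanishes at $t=-s$, and $z\leq2w$. Where $z>0$ we have $Hw=1$, so (F2) and \eqref{appell} give $Hz\geq-(f^++f^--2)_+$. By (F4),
\begin{equation}\label{zbound}
z(0,0)\leq\int_0^s\!\!\int G_{s-\sigma}(x)\,(f^++f^--2)_+\,dx\,d\sigma .
\end{equation}

\smallskip\noindent\emph{Step 3. The error term.}
Put $x=\sqrt s\,y$, $\sigma=s\theta$ and $\eps=s^{-1/2}$. Then
\[
\log f^\pm=\frac{\pm\frac\eps2\,e\cdot y\pm\frac{\eps^2}4\lambda|y|^2+\frac{\eps^2}4|e|^2\theta}{1\mp\eps^2\lambda\theta}
-\Big(\frac n2+2\Big)\log(1\mp\eps^2\lambda\theta).
\]
This is $O(\eps(1+|y|^2))$, and its first three $\eps$-derivatives are $O(1+|y|^2)$. Taylor's theorem gives, uniformly in $y\in\R^n$ and $\theta\in[0,1]$,
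\[
f^++f^--2=\eps^2\Big(\frac{(e\cdot y)^2}4+\frac{|e|^2\theta}2\Big)+O\big(\eps^3e^{|y|^2/8}\big).
\]
Since $\int G_{1-\theta}(y)(e\cdot y)^2dy=2(1-\theta)|e|^2$, the right side of \eqref{zbound} is at most
\[
\int_0^1\Big(\frac{(1-\theta)|e|^2}2+\frac{\theta|e|^2}2\Big)d\theta+O(\eps)=\frac{|e|^2}2+O(\eps).
\]
Letting $s\to\infty$ and using \eqref{endpoints} proves the inequality. It says that the continuous function $w+\frac14|x|^2$ is midpoint convex, hence convex.
\end{proof}

\subsection{Improvement to convexity}
The first step below adapts the usual argument for global solutions of obstacle problems; compare \cite{Caf,CPS}.

\begin{proof}[Proof of Theorem B]
Fix $V=(e,\lambda)$. The function $\phi:=(-S_Vw)_+$ is subcaloric by (F2), and bounded by Lemma \ref{lem:semi}. We must show that $M:=\sup\phi$ is zero. With $V_r:=(e,\lambda/r)$ we have, in the sense of distributions,
\begin{equation}\label{average}
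(S_Vw)(rx,r^2t)=\int_{-1}^1(1-|\theta|)\,\big(\partial^2_{V_r}w^r\big)\Big((x,t)+\frac\theta rV_r\Big)\,d\theta .
\end{equation}

\smallskip\noindent\emph{Step 1. Spatial directions.}
Let $\lambda=0$, and suppose that $M>0$. By Lemma \ref{lem:sup}, the left side of \eqref{average} converges locally in measure to $-M$ in $\{t<0\}$. By Lemma \ref{lem:rep} and (F1), the right side is bounded in $L^2_{\rm loc}$, so the convergence also holds in $L^1_{\rm loc}$. Hence any blow-down satisfies $\partial_e^2w^\infty=-M$ on $\R^n\times(-\infty,0)$. This is impossible, because $w^\infty\geq0$. Thus $w$ is convex in $x$.

\smallskip\noindent\emph{Step 2. General directions.}
The functions $w^r+\frac14|x|^2$ are convex, and locally bounded in $\{t<0\}$ uniformly in $r\geq1$. So all second derivatives of $w^r$ in $(x,t)$ are measures whose total variation on compact sets is uniformly bounded. In
\[
\partial_{V_r}^2w^r=\partial_e^2w^r+\frac{2\lambda}r\,\partial_e\partial_tw^r+\frac{\lambda^2}{r^2}\,\partial_t^2w^r
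\]
the first term is nonnegative by Step 1. The negative part of this measure therefore has mass $O(1/r)$ on compact sets. By \eqref{average}, $\phi(rx,r^2t)\to0$ in $L^1_{\rm loc}$, and Lemma \ref{lem:sup} gives $M=0$.
\end{proof}

In particular $\Delta w\geq0$, so every ancient solution satisfies
\begin{equation}\label{wt}
\partial_tw\geq-1 .
\end{equation}

\subsection{The gap between quadratic and exponential growth}

\begin{prop}\label{prop:gap}
If $w$ satisfies condition (2) of Theorem A, then
\begin{equation}\label{quadratic}
w(x,t)\leq C(1+|x|^2+|t|)\qquad\text{on }\R^n\times(-\infty,T).
\end{equation}
\end{prop}

\begin{proof}
We may assume $t_0=0$. Let $g_s:=P_sw(-s)$. By \eqref{duhamel}, $w(0)\leq g_s\leq w(0)+s$. The identity $G_s(x-y)^2=e^{|x|^2/2s}G_s(y)G_s(2x-y)$ and the Cauchy--Schwarz inequality give
\[
g_s(x)^2\leq e^{|x|^2/2s}\,g_s(0)\,g_s(2x).
\]
Set $A(r):=r^{-2}\max_{|x|\leq r}w(x,0)$, and take $s=r^2>w(0,0)$. Since $e^{1/2}<2$ and $g_s(0)\leq2r^2$, we get
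\[
A(r)^2\leq16A(2r)+4 .
\]
If $A(r)\geq40$, this implies $A(2r)/20\geq(A(r)/20)^2$, and by induction $A(2^jr)\geq20\cdot2^{2^j}$ for all $j$. As $\max_{|x|\leq\rho}w(x,0)$ is nondecreasing in $\rho$, the lower limit in (2) would then be at least $(\log2)/(2r)>0$.

Hence $A(r)<40$ for all large $r$, which is \eqref{quadratic} at $t=0$. For $t<0$ we use $w(t)\leq w(0)+|t|$, which follows from \eqref{wt}. For $t>0$ we use $w(t)\leq P_tw(0)$, which follows from \eqref{duhamel}.
\end{proof}

\section{A removable singularity theorem at infinity}\label{sec:removable}

We now show that a non-melting solution is exponentially close to a solution of the linear equation on a backward cone, and that this linear solution determines it everywhere.

\subsection{Exponential barriers and a maximum principle}
The barriers below are space-time versions of those used on wedges in \cite[Section 4.3]{GMM}.

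\begin{dfn}
An \emph{exponential barrier} is a function $E(x,t)=Ce^{\kappa(t-\ell(x))}$, where $C,\kappa>0$, $\ell$ is affine, and $\kappa|\nabla\ell|^2\leq\frac12$. We write $f\sim g$ if $|f-g|$ is bounded on $\R^n\times(-\infty,T)$ by a finite sum of exponential barriers.
\end{dfn}

The relation $\sim$ is an equivalence relation. A direct computation gives
\begin{equation}\label{barrier}
HE\leq0,\qquad P_\sigma E(t-\sigma)=e^{(\kappa^2|\nabla\ell|^2-\kappa)\sigma}E(t)\leq e^{-\kappa\sigma/2}E(t).
\end{equation}

\begin{lem}[Phragm\'en--Lindel\"of principle]\label{lem:PL}
Suppose that $f\sim g$, and that either $f$ and $g$ are both ancient solutions, or $Hf=Hg=1$. Then $f=g$.
\end{lem}

\begin{proof}
In both cases $z:=|f-g|$ is subcaloric, by (F2). By (F4) and \eqref{barrier}, $z(t)\leq P_\sigma z(t-\sigma)\to0$ as $\sigma\to\infty$.
\end{proof}

\subsection{Limits on backward cones}
Let $v$ be a convex function on $\R^n\times(-\infty,T)$ which is not nondecreasing in $t$, say $v(x_0,t_1)>v(x_0,t_2)$ with $t_1<t_2$. Any supporting affine function at $(x_0,t_1)$ then has negative slope in $t$. Thus
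\begin{equation}\label{support}
v(x,t)\geq c\,(\ell(x)-t)\qquad\text{for some $c>0$ and some affine $\ell$.}
\end{equation}

\begin{prop}\label{prop:limit}
Let $w$ be a non-melting ancient solution. Then $N\sim0$ and $N\leq C(1+|x|+|t|)$, and $h:=w-N$ belongs to $\mathscr H$.
\end{prop}

\begin{proof}
By Theorem B, \eqref{support} holds for $v=w$. Hence $K\subseteq\{t\geq\ell(x)\}$. Choose $\kappa>0$ with $\kappa|\nabla\ell|^2\leq\frac12$. Then $\chi_K\leq\min\{1,e^{\kappa(t-\ell)}\}$, and \eqref{barrier} gives
\[
N\leq\int_0^\infty\min\big\{1,e^{\kappa(t-\ell-\sigma/2)}\big\}\,d\sigma
\leq\min\Big\{\frac2\kappa e^{\kappa(t-\ell)},\ 2(t-\ell)_++\frac2\kappa\Big\}.
\]
This proves both bounds. Since $HN=-\chi_K$, we have $Hh=1$. Letting $s\to\infty$ in \eqref{duhamel}, we find
\[
h(x,t)=\lim_{s\to\infty}\Big(\int G_s(y)\,w(x-y,t-s)\,dy-s\Big).
\]
For each $s$ the expression in parentheses is convex in $(x,t)$. So $h$ is convex, hence continuous, and it is smooth because $Hh=1$. Finally, \eqref{support} and the bound on $N$ give $h(0,t)\to+\infty$ as $t\to-\infty$. Thus $\partial_th<0$ somewhere.
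\end{proof}

\begin{proof}[Proof of Theorem C]
Proposition \ref{prop:limit} gives the first statement, and shows that $w\sim h$. By Lemma \ref{lem:PL}, $h$ is the only element of $\mathscr H$ with $w\sim h$, and the map $w\mapsto h$ is injective.

Conversely, let $h\in\mathscr H$. Take $c$ and $\ell$ as in \eqref{support} for $v=h$, and choose $\kappa$ so that $E:=c\kappa^{-1}e^{\kappa(t-\ell)}$ is an exponential barrier. Since $E\geq c(t-\ell)$, the smooth function $\overline w:=h+E$ satisfies $\overline w\geq0$ and $H\overline w\leq1$. Exhaust $\R^n\times(-\infty,T)$ by relatively compact cylinders. On the $j$-th cylinder let $w_j$ solve \eqref{POP} with the values $\overline w$ on the parabolic boundary; this is the standard parabolic variational inequality \cite[Chapter 1]{Friedman}.

The function $(w_j-\overline w)_+$ is subcaloric by (F2), and $h-w_j$ is subcaloric because $Hw_j\leq1$. The maximum principle gives $h\leq w_j\leq h+E$. By (F1), a subsequence converges to an ancient solution $w$ with $h\leq w\leq h+E$. Thus $w\sim h$. Also $w(0,t)\to+\infty$ as $t\to-\infty$, so $w$ is not melting. Hence $w\mapsto h$.
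\end{proof}

\section{Quadric solutions and counterexamples to rigidity}\label{sec:examples}

Theorem C reduces the study of non-melting solutions to that of $\mathscr H$. Here we show that the polynomials in $\mathscr H$ correspond exactly to the functions \eqref{model}, and then describe the remaining elements.

\subsection{The solutions $w_q$}
The hypersurfaces $\{t=q_\sigma(x)\}$ are the confocal quadrics used in \cite{Iv,Ham,HC}. Writing them as a Hopf--Lax evolution lets us treat all cases at once. Set
\[
h_q(x,t):=\int_0^\infty\big(q_\sigma(x)-t\big)\,m_q(\sigma)\,d\sigma .
\]

\begin{lem}\label{lem:model}
The function $w_q$ solves \eqref{POP} on $\R^{n+1}$, and $\{w_q=0\}=\{t\geq q(x)\}$. Moreover $Hh_q=1$ and $w_q\sim h_q$.
\end{lem}

\begin{proof}
Let $A=D^2q$. Computing the minimum gives
\[
q_\sigma=q-\sigma\big\langle(I+2\sigma A)^{-1}\nabla q,\nabla q\big\rangle .
\]
It follows that
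\[
\partial_\sigma q_\sigma=-|\nabla q_\sigma|^2,\qquad
D^2q_\sigma=A(I+2\sigma A)^{-1},\qquad
m_q'=-(1+\Delta q_\sigma)\,m_q .
\]
Let $F:\R\to\R$ be smooth, with $F'$ and $F''$ bounded. Then
\[
m_q\,H\big[F(q_\sigma-t)\big]=m_q\big(F''|\nabla q_\sigma|^2+F'\,(1+\Delta q_\sigma)\big)
=-\partial_\sigma\big[m_qF'(q_\sigma-t)\big],
\]
and integration in $\sigma$ gives
\[
H\int_0^\infty F(q_\sigma-t)\,m_q\,d\sigma=F'(q-t).
\]
Taking $F(r)=r$ gives $Hh_q=1$. Letting $F$ tend to $r_+$ by mollification gives $Hw_q=\chi_{\{t<q\}}$. Since $q_\sigma\nearrow q$ as $\sigma\searrow0$, we have $\{w_q>0\}=\{t<q\}$, so $w_q$ is a solution.

Finally, choose an affine function $\ell\leq q$ and $\kappa>0$ with $\kappa|\nabla\ell|^2\leq\frac12$. Then $q_\sigma\geq\ell-\sigma|\nabla\ell|^2$, so
\[
0\leq w_q-h_q=\int_0^\infty(t-q_\sigma)_+m_q\,d\sigma
\leq\frac1\kappa\int_0^\infty e^{\kappa(t-\ell)+\sigma/2}e^{-\sigma}d\sigma=\frac2\kappa e^{\kappa(t-\ell)} .\qedhere
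\]
\end{proof}

\begin{prop}[Matching]\label{prop:match}
Let $h(x,t)=p(x)-\delta t$, where $\delta>0$ and $p$ is a convex polynomial of degree at most two with $\Delta p=1-\delta$. Then $h=h_q$ for some $q$.
\end{prop}

\begin{proof}
The map $q\mapsto h_q$ commutes with rigid motions of $\R^n$. We may therefore assume that
\[
p=\frac12\sum_{i=1}^k\beta_ix_i^2+\delta\,b\cdot x+c_0,
\qquad\beta_i>0,\quad\delta+\sum_{i=1}^k\beta_i=1,\quad b_1=\dots=b_k=0,
\]
where $0\leq k\leq n$. We look for $q=\sum_{i\leq k}x_i^2/(4a_i)+b\cdot x+c$, with all $a_i>0$. For such $q$,
\[
q_\sigma=\sum_{i=1}^k\frac{x_i^2}{4(a_i+\sigma)}+b\cdot x+c-\sigma|b|^2,\qquad
m_q=e^{-\sigma}\prod_{i=1}^k\Big(\frac{a_i}{a_i+\sigma}\Big)^{1/2}.
\]
Hence
\[
h_q=\frac12\sum_{i=1}^k\beta_i'x_i^2+\delta'(b\cdot x+c-t)-|b|^2\int_0^\infty\sigma m_q\,d\sigma,
\]
where $\delta'=\int_0^\infty m_q\,d\sigma$ and
\[
\frac{\beta_i'}{\delta'}=-\frac{\partial}{\partial a_i}\log\mathcal I(a),\qquad
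\mathcal I(a):=\int_0^\infty e^{-\sigma}\prod_{i=1}^k(a_i+\sigma)^{-1/2}\,d\sigma .
\]
Since $Hh_q=1$, we also have $\delta'+\sum\beta_i'=1$. It is thus enough to find $a$ with $\beta_i'/\delta'=\beta_i/\delta$ for all $i$. Indeed, then $\delta'=\delta$ and $\beta_i'=\beta_i$, and $c$ can be chosen to match the constant terms.

For $k=0$ there is nothing to find. For $k\geq1$, consider
\[
\Psi(a):=\log\mathcal I(a)+\frac1\delta\sum_{i=1}^k\beta_ia_i\in(-\infty,+\infty],\qquad a\in[0,\infty)^k .
\]
It is lower semicontinuous by Fatou's lemma. It tends to $+\infty$ as $|a|\to\infty$, because $\mathcal I(a)\geq C^{-1}(1+|a|)^{-k/2}$. So it attains a finite minimum at some $a$. If $a_i=0$, then Fatou's lemma and the divergence of $\int_0^1\sigma^{-3/2}d\sigma$ show that the right derivative of $\Psi$ in $a_i$ is $-\infty$, which contradicts minimality. Hence $a$ is an interior point, and $\nabla\Psi(a)=0$ is the required system.
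\end{proof}

\subsection{Solutions of exponential growth}
We use Widder's representation theorem (\cite{Widder}; see \cite{LZ} for general $n$): a nonnegative solution of the heat equation on $\R^n\times(-\infty,T)$ has the form $\int e^{\xi\cdot x+|\xi|^2t}d\mu(\xi)$, for a nonnegative measure $\mu$ on $\R^n$. Recall that $T>0$.

\begin{prop}\label{prop:LK}
The set $\mathscr H$ consists of the functions
\begin{equation}\label{LK}
h=p(x)-\delta t+\int_{\xi\neq0}\frac{e^{\xi\cdot x+|\xi|^2t}-1-\xi\cdot x}{|\xi|^2}\,d\mu(\xi),
\end{equation}
where $p$ and $\delta$ are as in Proposition \ref{prop:match}, and $\mu\geq0$ is a measure with $\int e^{\xi\cdot x+|\xi|^2t}d\mu<\infty$ for all $x\in\R^n$ and $t<T$.
\end{prop}

\begin{proof}
Denote the integral in \eqref{LK} by $h_1$. It is convex and satisfies $Hh_1=0$, and both $\partial_th_1$ and $D_x^2h_1$ tend to zero as $t\to-\infty$. So \eqref{LK} defines an element of $\mathscr H$.

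Conversely, let $h\in\mathscr H$, and let $\mu$ represent the nonnegative caloric function $\Delta h=\partial_th+1$. Put $\delta:=1-\mu(\{0\})$. Then $\partial_th\geq-\delta$, so $\delta>0$. Also $h-h_1=p(x)-\delta t$ for some $p$ with $\Delta p=1-\delta$. Letting $t\to-\infty$ shows that $D^2p\geq0$. The entries of $D^2p$ are therefore bounded harmonic functions, hence constants.
\end{proof}

\begin{rem}
Take for $\mu$ a point mass at some $\xi\neq0$. By Theorem C and Proposition \ref{prop:limit}, we obtain a solution whose maximum over $B_r$ grows like $e^{|\xi|r}$. It is neither stationary nor one of the $w_q$, and $|\xi|$ may be arbitrarily small. So condition (2) in Theorem A is sharp. It is also sharp among melting solutions, as shown by the planar fronts $c^{-2}(e^{c\eta}-1-c\eta)$, where $\eta=(x_1+ct)_+$ and $c>0$.
\end{rem}

\section{Uniqueness of global solutions}\label{sec:unique}

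We can now assemble the proof of the main theorem.

\begin{proof}[Proof of Theorem A]
That (3) implies (1) is clear from \eqref{model}. If (1) holds, then $\Delta w\leq1$. By Theorem B we get $0\leq D_x^2w\leq I$, and (2) follows.

Assume (2). By Proposition \ref{prop:gap}, $w$ satisfies \eqref{quadratic}. There are two cases.

\smallskip\noindent\emph{Case 1. The solution is not melting.}
Let $h=w-N\in\mathscr H$. By Proposition \ref{prop:limit}, $|h|\leq C(1+|x|^2+|t|)$. Apply the interior derivative estimates to the caloric function $h+t$, on backward cylinders of radius tending to infinity. This gives $D_x^3h=0$, $\nabla\partial_th=0$ and $\partial_t^2h=0$. Since $h\in\mathscr H$, it has the form considered in Proposition \ref{prop:match}, so $h=h_q$ for some $q$. By Lemma \ref{lem:model}, $w\sim h_q\sim w_q$. Lemma \ref{lem:PL} now gives $w=w_q$.

If also $w=w_{q'}$, then $|w_q-w_{q'}|$ is subcaloric on $\R^{n+1}$ and vanishes for $t<T$. By (F4) it vanishes identically. Comparing coincidence sets gives $q=q'$.

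\smallskip\noindent\emph{Case 2. The solution is melting.}
The function $\phi(x,t):=w(x,t)-w(x,t-1)$ is nonnegative, hence subcaloric by (F2). We claim that it is bounded. Given $(x,t)$, let $\rho=1+|x|+|t|^{1/2}$. For $y\in B_\rho(x)$, \eqref{quadratic} gives
\[
\int_{t-\rho^2}^t\phi(y,t')\,dt'\leq\int_{t-1}^tw(y,t')\,dt'\leq C\rho^2 ,
\]
and the claim follows from (F3).

Let $M=\sup\phi$. We have $\phi(rx,r^2t)=r^2\big(w^r(x,t)-w^r(x,t-r^{-2})\big)$, so Lemma \ref{lem:sup} shows that any blow-down satisfies $\partial_tw^\infty=M$. On the other hand, $0\leq w(0,t)\leq w(0,0)$ for $t<0$, so $w^\infty(0,t)=0$ for all $t<0$. Hence $M=0$. Thus $w$ is both periodic and nondecreasing in $t$, and so it is stationary.
\end{proof}

\section{A classification result for needle crystals}\label{sec:needle}

We first restate Theorem A for the supercooled Stefan problem. The function $\tau$ below is the freezing time, and the hypothesis on it says that every bounded region is eventually solid.

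\begin{thm}\label{thm:stefan}
Let $\tau:\R^n\to[-\infty,\infty)$ be measurable, locally bounded above, and not almost everywhere $-\infty$. Let $u\in L^1_{\rm loc}(\R^{n+1})$ be positive almost everywhere on $\{t<\tau(x)\}$ and zero elsewhere, and suppose that
\begin{equation}\label{stefan}
\partial_tu-\Delta u=\partial_t\chi_{\{t<\tau(x)\}}
\end{equation}
in the sense of distributions. Then there is a convex polynomial $q$ of degree at most two such that, almost everywhere,
\begin{equation}\label{temp}
\tau=q,\qquad u=-\partial_tw_q=\int_0^\infty\chi_{\{q_\sigma(x)>t\}}\,m_q(\sigma)\,d\sigma .
\end{equation}
\end{thm}

\begin{proof}
Following Duvaut \cite{Duvaut}, let $w(x,t):=\int_t^\infty u(x,t')\,dt'$. This function is locally integrable, because $\tau$ is locally bounded above. By \eqref{stefan}, the distribution $Hw-\chi_{\{t<\tau\}}$ is independent of $t$. Over each bounded open subset of $\R^n$ it vanishes for large $t$, so it vanishes identically. In particular, $w$ has a continuous representative. As $\{w>0\}=\{t<\tau\}$ up to a null set, $w$ is an ancient solution with $\partial_tw=-u\leq0$. It is not stationary, since $u\not\equiv0$. Theorem A gives $w=w_q$, and \eqref{temp} follows.
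\end{proof}

\begin{proof}[Proof of Theorem D]
The condition on $\partial_\nu u$ shows that $u\not\equiv0$, so $u>0$ in $\Omega$ by the strong maximum principle. Extend $u$ by zero. The boundary conditions in \eqref{needle} give $\Delta u+\partial_nu=\partial_n\chi_\Omega$ in $\R^n$, in the sense of distributions. Hence $u(x-t\ee_n)$ solves \eqref{stefan} with $\tau(x)=x_n-\zeta(x')$, and Theorem \ref{thm:stefan} applies. The value of $\sup u$ is obtained by letting $t\to-\infty$ in \eqref{temp}.
\end{proof}

\begin{rem}
If $\zeta\leq C(1+|x'|)$ with $C>0$, then Theorem D also covers the model in which heat diffuses in the solid. Suppose that the temperature $\vartheta$ of the solid is bounded, vanishes continuously on the interface, and solves $k\Delta\vartheta+\partial_n\vartheta=0$ with $k>0$. For large $R$, the function $\psi=2C\sqrt{R^2+|x'|^2}-x_n$ is a supersolution which is positive in the solid and tends to infinity there. So $|\vartheta|\leq\eps\psi$ for all $\eps>0$. Thus $\vartheta=0$, and the problem reduces to \eqref{needle}.
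\end{rem}

Theorem \ref{thm:stefan} also gives a converse to the constructions of Frank \cite{Frank} and Ham \cite{Ham}, in which the solid at time $t>0$ is $\sqrt t\,D$.

\begin{cor}[Self-similar crystals]\label{cor:selfsim}
Let $n\geq2$, and let $D\subset\R^n$ be a nonempty bounded $C^2$ domain with connected exterior and outer unit normal $\nu$. Suppose that $U\in C^2(\R^n\setminus\overline D)\cap C^1(\R^n\setminus D)$ tends to a constant $\delta>0$ at infinity, and that
\[
\Delta U+\tfrac12\,y\cdot\nabla U=0\ \text{ outside }\overline D,\qquad
U=0,\quad\partial_\nu U=\tfrac12\,y\cdot\nu\ \text{ on }\partial D .
\]
Then $D$ is an ellipsoid centered at the origin.
\end{cor}

\begin{proof}
The maximum principle gives $0<U<\delta$ outside $\overline D$, and Hopf's lemma gives $y\cdot\nu>0$ on $\partial D$. So $D$ is strictly star-shaped about the origin, and $D=\{\tau<1\}$ for a continuous function $\tau\geq0$ which is homogeneous of degree two.

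Define $u:=\delta$ for $t\leq0$, $u:=U(x/\sqrt t)$ for $0<t<\tau(x)$, and $u:=0$ elsewhere. Then \eqref{stefan} holds for $t<0$ and for $t>0$. It also holds across $t=0$, because $u(t)\to\delta$ and $\chi_{\{t<\tau\}}\to1$ in $L^1_{\rm loc}(\R^n)$ as $t\searrow0$. By Theorem \ref{thm:stefan}, $\tau$ is a quadratic form. It is positive definite because $D$ is bounded.
\end{proof}

\section{Local models at small scales}\label{sec:local}

We finish with Theorem E. It uses the optimal regularity estimate \cite{CPS}: if $0\leq w\leq M$ solves \eqref{POP} in $B_1\times(-1,1)$, then
\begin{equation}\label{optimal}
|D_x^2w|+|\partial_tw|\leq C(n,M)\qquad\text{in }B_{1/2}\times(-\tfrac14,\tfrac14).
\end{equation}

\begin{proof}[Proof of Theorem E]
Suppose that the statement fails for solutions $w_j$ and scales $r_j\to0$. Since $w_j\geq0$ and $w_j(0,0)=0$, we have $\nabla w_j(0,0)=0$. By \eqref{optimal},
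\[
r_j^{-2}w_j(r_jx,r_j^2t)\leq C(|x|^2+|t|)
\]
on cylinders which exhaust $\R^{n+1}$. By (F1), a subsequence converges locally uniformly to a solution $W$ on $\R^{n+1}$ with the same bound. By Theorem A, $W$ is stationary or equal to some $w_q$. For large $j$ this contradicts the choice of $w_j$ and $r_j$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB93}
{\sc Ben Amar, M., and Brener, E.}
Theory of pattern selection in three-dimensional nonaxisymmetric dendritic growth.
{\em Phys. Rev. Lett. 71} (1993), 589--592.

\bibitem{BB95}
{\sc Ben Amar, M., and Brener, E.}
Parity-broken dendrites.
{\em Phys. Rev. Lett. 75} (1995), 561--564.

\bibitem{BDM}
{\sc Blanchet, A., Dolbeault, J., and Monneau, R.}
On the continuity of the time derivative of the solution to the parabolic obstacle problem with variable coefficients.
{\em J. Math. Pures Appl. 85} (2006), 371--414.

\bibitem{Caf}
{\sc Caffarelli, L.~A.}
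The regularity of free boundaries in higher dimensions.
{\em Acta Math. 139} (1977), 155--184.

\bibitem{CPS}
{\sc Caffarelli, L., Petrosyan, A., and Shahgholian, H.}
Regularity of a free boundary in parabolic potential theory.
{\em J. Amer. Math. Soc. 17} (2004), 827--869.

\bibitem{DF}
{\sc DiBenedetto, E., and Friedman, A.}
Bubble growth in porous media.
{\em Indiana Univ. Math. J. 35} (1986), 573--606.

\bibitem{Dive}
{\sc Dive, P.}
Attraction des ellipso\"ides homog\`enes et r\'eciproques d'un th\'eor\`eme de Newton.
{\em Bull. Soc. Math. France 59} (1931), 128--140.

\bibitem{Duvaut}
{\sc Duvaut, G.}
R\'esolution d'un probl\`eme de Stefan (fusion d'un bloc de glace \`a z\'ero degr\'e).
{\em C. R. Acad. Sci. Paris S\'er. A 276} (1973), 1461--1463.

\bibitem{EFW}
{\sc Eberle, S., Figalli, A., and Weiss, G.~S.}
Complete classification of global solutions to the obstacle problem.
{\em Ann. of Math. (2) 201} (2025), 167--224.

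\bibitem{ESW}
{\sc Eberle, S., Shahgholian, H., and Weiss, G.~S.}
On global solutions of the obstacle problem.
{\em Duke Math. J. 172} (2023), 2149--2193.

\bibitem{FRS}
{\sc Figalli, A., Ros-Oton, X., and Serra, J.}
The singular set in the Stefan problem.
{\em J. Amer. Math. Soc. 37} (2024), 305--389.

\bibitem{Frank}
{\sc Frank, F.~C.}
Radially symmetric phase growth controlled by diffusion.
{\em Proc. Roy. Soc. London Ser. A 201} (1950), 586--599.

\bibitem{Friedman}
{\sc Friedman, A.}
{\em Variational Principles and Free-Boundary Problems.}
Wiley, New York, 1982.

\bibitem{FS}
{\sc Friedman, A., and Sakai, M.}
A characterization of null quadrature domains in $\R^N$.
{\em Indiana Univ. Math. J. 35} (1986), 607--610.

\bibitem{GMM}
{\sc Gama, E.~S., Mart\'in, F., and M\o ller, N.~M.}
Uniqueness of tangent planes and (non-)removable singularities at infinity for collapsed translators, 2025.
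arXiv:2509.11473.

\bibitem{Ham}
{\sc Ham, F.~S.}
Shape-preserving solutions of the time-dependent diffusion equation.
{\em Quart. Appl. Math. 17} (1959), 137--145.

\bibitem{Hamilton}
{\sc Hamilton, R.~S.}
A matrix Harnack estimate for the heat equation.
{\em Comm. Anal. Geom. 1} (1993), 113--126.

\bibitem{HC}
{\sc Horvay, G., and Cahn, J.~W.}
Dendritic and spheroidal growth.
{\em Acta Metall. 9} (1961), 695--705.

\bibitem{How}
{\sc Howison, S.~D.}
Similarity solutions to the Stefan problem and the binary alloy problem.
{\em IMA J. Appl. Math. 40} (1988), 147--161.

\bibitem{Iv}
{\sc Ivantsov, G.~P.}
Temperature field around a spherical, cylindrical and needle-shaped crystal growing in a supercooled melt (in Russian).
{\em Dokl. Akad. Nauk SSSR 58} (1947), 567--569.

\bibitem{Langer}
{\sc Langer, J.~S.}
Instabilities and pattern formation in crystal growth.
{\em Rev. Modern Phys. 52} (1980), 1--28.

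\bibitem{LZ}
{\sc Lin, F., and Zhang, Q.~S.}
On ancient solutions of the heat equation.
{\em Comm. Pure Appl. Math. 72} (2019), 2006--2028.

\bibitem{MCS}
{\sc McFadden, G.~B., Coriell, S.~R., and Sekerka, R.~F.}
Analytic solution for a non-axisymmetric isothermal dendrite.
{\em J. Crystal Growth 208} (2000), 726--745.

\bibitem{Sakai}
{\sc Sakai, M.}
Null quadrature domains.
{\em J. Analyse Math. 40} (1981), 144--154.

\bibitem{Widder}
{\sc Widder, D.~V.}
The role of the Appell transformation in the theory of heat conduction.
{\em Trans. Amer. Math. Soc. 109} (1963), 121--134.

\end{thebibliography}
\end{document}
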